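\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ht}{\mathrm{H}}
\newcommand{\Sig}{\Sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Mod}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\Ycal}{\mathcal{Y}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
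\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\begin{document}
\title[Finiteness and rigidity in families]
{On finiteness and rigidity of $J$-holomorphic curves in families of almost complex structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,\omega)$ be a closed symplectic three-fold. We show that a family of
compatible almost complex structures, with any finite number of parameters, may be
perturbed so that for \emph{every} member $J$, all $J$-holomorphic curves of
non-positive Chern number are rigid to a finite order, in the sense of a
\L ojasiewicz inequality. If $c_1(M)=0$, every member then has finitely many
curves of each genus in each homology class. In this case finiteness, which was
known for generic $J$, fails only in infinite codimension.
\end{abstract}
\maketitle

\section{Introduction}
Throughout this paper $(M,\omega)$ is a closed connected symplectic manifold of
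real dimension six, and $\Jcal=\Jcal^\infty(M,\omega)$ is the space of smooth
$\omega$-compatible almost complex structures, with the $C^\infty$ topology.
A \emph{$J$-curve} is the image of a somewhere injective $J$-holomorphic map from
a closed connected Riemann surface. Its genus, area and homology class are those of
this map. The set $\Mod_g(M,\beta;J)$ of $J$-curves of genus $g$ and class
$\beta$ has expected dimension zero when $c_1(M).\beta=0$. For such classes
Eftekhary \cite{E} proved that, if $J$ is generic and the divisibility of $\beta$
is at most $4$, this set is finite and its elements are embedded and $4$-rigid.
Wendl \cite{W} removed the restriction on the divisibility by proving the
super-rigidity conjecture of Bryan and Pandharipande \cite{BP}. Doan and Walpuski
\cite{DW1} then obtained finiteness for all genera together.

These results concern a single generic $J$, and they derive finiteness from the
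injectivity of the normal Cauchy-Riemann operator on branched covers of embedded
curves. This injectivity is lost along walls of codimension one in $\Jcal$, and
embeddedness is lost in codimension two (see \cite{DW2,BS}). We will show that a
non-linear form of rigidity survives in every finite codimension, and that for
Calabi-Yau three-folds the same is true of finiteness.

\begin{defn}\label{defn:rigid}
A finite union $C$ of $J$-curves is called \emph{finitely rigid} if for every
$\Lambda>0$ there are an integer $N$, a neighbourhood $U$ of $C$ in $M$ and a
neighbourhood $\Vcal$ of $J$ in $\Jcal$ such that
\[
\max_{p\in C'}\ \dist(p,C)^N\leq \|J'-J\|_{C^0}
\]
for every $J'\in\Vcal$ and every $J'$-curve $C'\subset U$ whose genus and area are
at most $\Lambda$.
\end{defn}

Here $C$ may be singular and reducible, and $C'$ may be close to any multiple cover
of $C$. For $J'=J$ the inequality says that the only such curves $C'$ are the
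components of $C$. An embedded super-rigid curve is finitely rigid, by
\cite[proposition B.1]{W} and the implicit function theorem.

Let $N_M$ be the positive generator of the image of $c_1(M):\Ht_2(M,\Z)\to\Z$,
and set $N_M=\infty$ if this image is zero. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\{J_\tau\}_{\tau\in P}$ be a smooth family in $\Jcal$, where $P$ is a compact
manifold of any dimension, possibly with boundary. Let $P_0\subset P$ be closed,
possibly empty. There are smooth families, arbitrarily $C^\infty$-close to the
given one and equal to it over $P_0$, in which every member $J$ over $P-P_0$ has
the following properties.
\begin{itemize}
\item[(a)] Every finite union of $J$-curves $C_i$ with $c_1(M).[C_i]\leq 0$ for
all $i$ is finitely rigid.
\item[(b)] If $\dim P<2N_M$, then $\Mod_g(M,\beta;J)$ is finite for every
$g\geq0$ and every $\beta\in\Ht_2(M,\Z)$ with $c_1(M).\beta=0$.
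\end{itemize}
\end{thm}

Part (b) applies to paths in every symplectic three-fold, and to families of
every dimension when $c_1(M)=0$. Some $J$ have to be excluded, as the product
complex structure on $T^6$ shows. So for Calabi-Yau three-folds the codimension
in the theorem is the best possible.

Let $\Jcal_{fin}$ be the set of $J$ which satisfy (a), and for which
$\bigcup_g\Mod_g(M,\beta;J)$ is finite whenever $c_1(M).\beta=0$.

\begin{cor}\label{cor:main}
The space $\Jcal_{fin}$ is $(2N_M-2)$-connected. In particular it is always path
connected, and it is weakly contractible if $c_1(M)=0$.
\end{cor}

Earlier work on families deals with paths. Doan and Walpuski
\cite[section 2.7]{DW2} describe how super-rigidity fails along a generic path.
Bai and Swaminathan \cite{BS} determine the bifurcations at walls of
``elementary type'', which is enough for twice a primitive class. Ionel and
Parker \cite{IP} avoid the question by working with clusters, which are allowed to
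contain infinitely many curves.

Our proof does not classify walls, and it does not use super-rigidity. Its model
is Tougeron's theorem that finite determinacy of map germs fails only in infinite
codimension \cite{To}. Suppose that $C$ is not finitely rigid, so that there are
curves at distances $\delta\to0$ from $C$ which are $J$-holomorphic up to every
power of $\delta$. In section~\ref{sec:reductions} we merge those sheets of these
curves which agree up to every power of $\delta$, and obtain approximate curves
which are somewhere injective in a quantitative sense. In
section~\ref{sec:expansion} we show that, for real analytic $J$, such a sequence
forces the existence of continuous arcs of approximate curves. In
section~\ref{sec:transversality} we show that in a random analytic family no member
has such arcs.

Several of the tools are borrowed. Averaging nearby sheets is the idea behind
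Almgren's center manifold. Random polynomial perturbations were used to control
periodic orbits by Kaloshin and Hunt \cite{KH}. Our expansions on necks resemble
Dulac series, and the reduction to finitely many parameters follows Douady
\cite{Do}.

\section{Moduli space near a stable map}\label{sec:moduli}
Fix a real analytic structure on $M$ for which $\omega$ is analytic \cite{KL}, an
analytic embedding of $M$ in the open unit ball of some $\R^q$, and an analytic
retraction $\Pi$ of a neighbourhood onto $M$. Fix also an analytic $J_*\in\Jcal$.
The formula
\[
J(Y)=J_*(1+Y)(1-Y)^{-1}
\]
identifies $\Jcal$ with the set of symmetric $J_*$-anti-linear endomorphisms $Y$
of $TM$ with $\|Y\|_{C^0}<1$. Let $\Upsilon_1,\dots,\Upsilon_{q'}$ be analytic
sections which span the bundle of such endomorphisms. We will use that solutions of
analytic elliptic systems are analytic, with interior estimates which are uniform
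when the data are uniformly bounded \cite{Mo}.

We write $a\lesssim b$ if $a$ is at most a constant times $b$, where the constant
does not depend on the index of a sequence, on the gluing parameters, or on the
small scales which appear below. Once a sequence $\delta_j\to0$ is fixed, a
sequence $a_j\geq0$ is called \emph{negligible} if $a_j=O(\delta_j^N)$ for all
$N$, and \emph{moderate} if $a_j\geq\delta_j^K$ for some $K$ and all large $j$.
Every sequence has a subsequence of one of these two kinds. We often drop the index
$j$ and pass to subsequences without comment.

For small $t\in\CC$ let $A_t=\{zw=t,\ |z|\leq1,\ |w|\leq1\}$, with the metric
induced from $\CC^2$. For a function $\xi$ on $A_t$ set
\[
\Hcal\xi=\sum_{i\geq0}\xi_i'z^i+\sum_{i>0}\xi_i''w^i,
\]
where $\xi_i'$ and $\xi_i''$ are the Fourier coefficients of $\xi$ on $|z|=1$ and
on $|w|=1$. If $\xi$ is holomorphic, then $\Hcal\xi=\xi$.

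\begin{lem}\label{lem:neck}
For $2<p<\infty$ the operator $\Hcal$ is bounded on $W^{1,p}(A_t)$, and
\[
\|\xi\|_{C^{1-2/p}}\lesssim\|\xi\|_{1,p}\lesssim\|\dbar\xi\|_p+\|\Hcal\xi\|_{1,p}.
\]
All the bounds are uniform in $t$.
\end{lem}
\begin{proof}
Each half $\{|z|\geq|w|\}$, $\{|w|\geq|z|\}$ is a disc with a small round hole, so
the Sobolev inequality is uniform. The metric of $A_t$ dominates $|dz|^2$, and the
$L^p$ norm of a one-form decreases when the conformal factor increases. Hence
pull-back from the $z$-disc, and likewise from the $w$-disc, is uniformly bounded
in $W^{1,p}$. This bounds $\Hcal$. It also shows that the Cauchy transform in $z$
on the first half, plus that in $w$ on the second half, is a uniformly bounded
right inverse $T$ of $\dbar$. Finally, $\xi=T\dbar\xi+\Hcal(\xi-T\dbar\xi)$.
\end{proof}

We now recall the usual Kuranishi charts. Let $f_0:\Sig_0\to M$ be a non-constant
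stable $J_0$-holomorphic map of genus $g$ and class $\beta$. Make the domain
stable by adding $l$ marked points at which $f_0$ is immersed. Near the image of
each of them choose an analytic submersion to $\R^2$, whose zero set meets $f_0$
transversely at that point. For a nearby map $u$, let $\mathsf s(u)\in\R^{2l}$ be
the values of these submersions at the images of the marked points.

Let $\Sig_\sigma$, $\sigma=(s,t)\in\CC^{3g-3+l}$, be the universal deformation of
the marked curve. Near the $i$-th node its total space has holomorphic coordinates
in which the fibers are $zw=t_i$. Give the fibers the metrics induced from the
total space, trivialize the family smoothly outside the necks, and extend $f_0$ to
a smooth map $f$ on the total space. Nearby maps are written as $\exp_f\xi$, and
their bundles of $(0,1)$-forms are identified by parallel transport and projection.

By unique continuation, there is a finite dimensional space $E$ of smooth
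$(0,1)$-forms which spans the cokernel of the linearized operator $D_0$ of $f_0$
and is supported in small discs away from the nodes. We take these discs so small
that their images, under all maps considered below, lie in disjoint closed balls
which are too small to contain a curve. Let $\lambda(\xi)$ be a finite list of real
components of $\xi$ at \emph{evaluation points}, different from the nodes and the
marked points, such that $(\xi,e)\mapsto(D_0\xi-e,\lambda(\xi))$ is an isomorphism.

\begin{lem}\label{lem:chart}
There are $\eps_0>0$, a neighbourhood $X$ of zero in the space of pairs
$x=(\sigma,y)$, and a $C^3$-neighbourhood $\Vcal_0$ of $J_0$, such that the
following hold for $J\in\Vcal_0$.
\begin{enumerate}
\item For $x\in X$ the equations $\dbar_Ju=e\in E$, $\lambda(u)=y$ have a unique
small solution $(u_x,e_x)$ on $\Sig_\sigma$. This solution, its first two
derivatives in $J$, and the inverse of the linearized equations are uniformly
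bounded, with $W^{1,4}$ norms on maps and $L^4$ norms on forms. Where all
$|t_i|\geq\rho$, both $e_x$ and the values of $u_x$ away from the nodes are locally
Lipschitz in $x$, with constant $\lesssim1/\rho$.
\item If $v:\Sig_\sigma\to M$ is uniformly $\eps_0$-close to $f$, then
$\|dv\|_8\lesssim1+\|\dbar_Jv\|_8$. If moreover $\|\dbar_Jv\|_4\leq\eps_0$ and
$x=(\sigma,\lambda(v))\in X$, then
\[
\|v-u_x\|_{1,4}+|e_x|\lesssim\|\dbar_Jv\|_4 .
\]
\end{enumerate}
\end{lem}
\begin{proof}
This is the standard gluing argument, see \cite[chapter 10]{MS}. For the
linearization $D$ at $f|_{\Sig_\sigma}$, lemma~\ref{lem:neck} and interior
estimates give $\|\xi\|_{1,p}\lesssim\|D\xi\|_p+\|\xi\|_\infty$. By the uniform
H\"older bound and the Arzel\`a-Ascoli theorem, the linearized equations are
uniformly injective for $(\sigma,J)$ near $(0,J_0)$. Their index is zero, so they
are uniformly invertible. Moreover $\|\dbar_Jf\|_4\to0$ as
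$(\sigma,J)\to(0,J_0)$, and the inverse function theorem applies. The non-linear
terms are $O(|\xi||\nabla\xi|+|\xi|^2)$, so they can be absorbed when
$\|\xi\|_\infty$ is small. This gives (2). Finally, multiplying $t_i$ by a number
close to $1$ amounts to a proportionally small change of the complex structure on
a fixed collar. So the solutions are uniformly Lipschitz in $\log t_i$, as they are
in $s$ and $y$.
\end{proof}

The Kuranishi map and the dimension of the chart are
\begin{equation}\label{eq:F}
F(x,J)=(e_x,\mathsf s(u_x))\in\R^n,\qquad n=\dim E+2l,\qquad
\dim X=n+2c_1(M).\beta .
\end{equation}
We say that the chart \emph{contains} a stable $J$-holomorphic map if that map is
isomorphic to some $u_x$ with $t=0$ and $F(x,J)=0$, at distance less than $\eps_0$
from $f$. Pairs consisting of $J$ and a stable map with a given topological type of
domain form a second countable space. We may thus fix countably many charts which
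together contain all stable maps for all $J$.

A \emph{box} is a set $B=D\times D'\subset\R^2\times\R^4$ in analytic coordinates
$(\zeta,v)$ on $M$, where $D$ and $D'$ are balls. We use only the boxes obtained
from a countable atlas by rational affine changes of coordinates. A \emph{window}
of a chart is a box $B$ together with a set $\Ucal$ from a countable base of
$X\times\Vcal_0$, at a positive distance from the boundary, such that for
$(x,J)\in\Ucal$:
\begin{itemize}
\item $u_x^{-1}(B)$ stays at a definite distance from the nodes, the marked
points, the evaluation points and the support of $E$;
\item it consists of a fixed positive number of discs, each mapped
diffeomorphically onto the graph of a function $D\to\frac12D'$, with uniform $C^1$
bounds for these functions, the parametrizations and their inverses.
\end{itemize}
The graphs are called the \emph{sheets} of $u_x$. The \emph{distance} between two
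graphs $v,v'$ is $\sup_{D/2}|v-v'|$. There are countably many windows. By the
choice of the support of $E$, the image of a stable map contained in the chart has
a non-empty open subset around each point of which there are arbitrarily small
windows.

\section{Rigidity; reduction to approximate simple curves}\label{sec:reductions}
Let $J\in\Jcal$, and let $C$ be a finite union of $J$-curves of non-positive Chern
number which is not finitely rigid. Then there are $J_j\to J$ in $\Jcal$, and
$J_j$-curves $C_j$ of bounded genus and area, such that
\[
\delta_j:=\max_{p\in C_j}\dist(p,C)\to0,\qquad\|J_j-J\|_{C^0}<\delta_j^{\,j}.
\]
By interpolation, $\eps_j=\|J_j-J\|_{C^2}+\delta_j^{\,j}$ is negligible. In this
section we prove the following.

\begin{prop}\label{prop:reduction}
After passing to a subsequence, there are a chart with $\dim X\leq n$, a stable
$J$-holomorphic map $u_{x_\infty}$ contained in it, a window $(B,\Ucal)$ with
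$(x_\infty,J)\in\Ucal$ in which $C$ is a single graph, and points
$x_j\to x_\infty$, with these properties.
\begin{enumerate}
\item $|F(x_j,J)|$ is negligible, and all the gluing parameters $|t_i|$ of $x_j$
are moderate.
\item The image of $u_{x_j}$ lies within $3\delta_j$ of $C$. The energy of
$u_{x_j}$ over any ball in $M$ of radius $s\geq\delta_j$ is $\lesssim s^2$.
\item The distances of the sheets of $u_{x_j}$ from one another, and from $C$, are
moderate.
\end{enumerate}
\end{prop}

We begin with some potential theory. If $w$ is a section of a Hermitian bundle over
a Riemann surface, with a unitary connection of curvature $\mathsf F$, then where
$w\neq0$
\begin{equation}\label{eq:log}
\Delta(-\log|w|)\leq\kappa+\dv V,\qquad
|V|\lesssim\frac{|\dbar w|}{|w|},\qquad
0\leq\kappa\lesssim\frac{|\dbar w|^2}{|w|^2}+|\mathsf F| .
\end{equation}
Indeed, the angular form $\mathrm{Im}\langle\nabla w,w\rangle/|w|^2$ differs from
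$*d\log|w|$ by $O(|\dbar w|/|w|)$. Its differential is a positive multiple of
$(|(\partial w)^\perp|^2-|(\dbar w)^\perp|^2)/|w|^2$, up to $O(|\mathsf F|)$,
where $\perp$ denotes the component orthogonal to $\CC w$. The same computation is
used in \cite{Z}.

Suppose that $h\geq0$ satisfies $\Delta h\leq\kappa+\dv V$, and put
$h_b=\min(h,b)$. Testing against $\chi^2(b-h)_+$, for a compactly supported
$0\leq\chi\leq1$, gives
\begin{equation}\label{eq:test}
\int\chi^2|\nabla h_b|^2\leq b\int\chi^2\kappa+\int\chi^2|V||\nabla h_b|
+\int(b-h)_+|\nabla\chi^2|\,(|V|+|\nabla h|).
\end{equation}

\begin{lem}\label{lem:propagation}
On a Riemannian surface, let $D_x$ be discs centered at the points $x$ of a set
$\Gamma$, whose doubles are conformal and uniformly bi-Lipschitz to a fixed
Euclidean disc. Suppose that $h\geq0$ satisfies $\Delta h\leq\kappa+\dv V$ on the
doubles, with $\kappa$ and $V$ bounded. We allow $h$ to tend to $+\infty$ at
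isolated points. Set $h_*(x)=\inf_{D_x}h$.
\begin{enumerate}
\item $\int_{D_x}(h+|\nabla h|)\lesssim1+h_*(x)$.
\item Suppose that $\Gamma$ is connected, that $\Omega=\bigcup D_x$ has area
$\lesssim\ell$ with $\ell\geq1$, and that $\int_\Omega|\nabla h_b|^2\lesssim b$
for $1\leq b\leq\sup h$. Then $\sup_\Gamma h_*\lesssim\inf_\Gamma h_*+\ell$.
\end{enumerate}
\end{lem}
\begin{proof}
On the double of $D_x$, $h$ is the sum of a superharmonic function and a function
which is bounded in $W^{1,4}$. So (1) is the weak Harnack inequality. For (2), take
$x_0,x_1\in\Gamma$ with $b=h_*(x_1)\geq1$. The mean of $h_b$ equals $b$ on
$D_{x_1}$, and is $\lesssim1+h_*(x_0)$ on $D_{x_0}$. Join these discs by a chain
of overlapping discs, centered at distinct points of a maximal separated subset of
$\Gamma$. The chain has bounded multiplicity. By the Poincar\'e inequality, the two
means differ by $\lesssim\int_\Omega|\nabla h_b|\lesssim\sqrt{\ell b}$. Hence
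$b\lesssim h_*(x_0)+\ell$.
\end{proof}

\noindent{\bf Reduction 1.} We first remove the points where curvature concentrates.
Let $u:\widehat\Sig\to M$ be the disjoint union of the normalizations of $C_j$ and
$C$. Each component is a branched minimal surface for the metric of its own almost
complex structure, and we use this metric for its normal bundle and its second
fundamental form $A$. Distances in $M$ are measured with the metric of $J$. The two
metrics differ by $O(\eps)$ in $C^2$.

The Gauss equation and the Gauss-Bonnet formula bound both $\int|A|^2$ and the
number of critical points of $u$. Fix a small $r_0>0$. For $p\in M$ let $s(p)$ be
the largest radius $s\leq r_0$ for which the integral of $|A|^2$ over the preimage
of $B(p,s)$ is at most the constant in the small curvature estimate of Choi and
Schoen \cite{CS}, whose proof applies in any codimension. Apply Vitali's lemma to
the balls $B(p,s(p))$ with $s(p)<r_0$. The number of disjoint balls selected is
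bounded. Let $Z$ consist of their centers, the critical values of $u$, and one
arbitrary point. Then
\[
|A|\lesssim1/d,\qquad\text{where}\quad
d=\min\big(r_0,\min_{z\in Z}r_z\big),\quad r_z=\dist(\cdot,z).
\]
We also write $d$ for $d\circ u$. Let $D_x\subset\widehat\Sig$ be the intrinsic
disc of radius $c_0d(x)$, for a small fixed $c_0$. After rescaling by $1/d(x)$,
the disc $10D_x$ is a nearly flat graph with all derivatives bounded.

The monotonicity formula bounds the area in a ball of radius $s$ by a multiple of
$s^2$. It also bounds the total mass of the measure
\[
\mu=u_*\Big[\Big(1+|A|^2+\sum_{z\in Z}\mathbf 1_{r_z<2r_0}\,
|\nabla^\perp\log r_z|^2\Big)\,\mathrm{area}\Big].
\]
Set $\theta(x)^2=\mu\big(B(u(x),d(x)/2)\big)$. Interior elliptic estimates on the
rescaled graphs give
\begin{equation}\label{eq:theta}
d\,\big(1+|A|+|\nabla^\perp\log r_z|\big)\lesssim\theta\lesssim1
\qquad\text{for $z$ with } r_z=d,
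\end{equation}
and the same without the last term where $d=r_0$. Suppose that $\theta(x)$ is small
and $d(x)\geq\eps$. Then each disc $10D_y$ with $u(y)\in B(u(x),d(x)/4)$ is, in
normal coordinates at $z$ rescaled by $1/d(x)$, within $O(\theta(x))$ in $C^3$ of
\emph{a complex line through the origin}. Indeed, the first two terms of $\mu$
make it this close to an affine complex line, and the third term bounds the
distance of this line from the origin.

Give $\{d>0\}\subset\widehat\Sig$ the metric $\hat g$, which is $d^{-2}$ times the
induced metric. The area bound and Fubini's theorem give
\begin{equation}\label{eq:area}
\int\theta^2\,\mathrm{area}_{\hat g}\lesssim1,\qquad
\mathrm{area}_{\hat g}\{d\geq s\}\lesssim\log(1/s)\quad\text{for } s\leq1/2.
\end{equation}
For the same reason, for each fixed $c>0$ the set $\{\theta\geq c\}$ is covered by
a bounded number of discs $D_x$.\\

\noindent{\bf Reduction 2.} We next show that two sheets which are extremely close
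somewhere remain so. Fix a small $c_1>0$. Let $\Rcal$ be the set of pairs
$x\neq y$ in $\widehat\Sig$, with $d(x)>0$, such that a neighbourhood of $y$ is the
graph $\exp(w)$ of a normal section $w$ near $x$, with $y$ lying over $x$, and
\[
Q:=|w|^2/d^2+|\nabla w|^2<c_1^2\quad\text{at }x.
\]
The projection $(x,y)\mapsto x$ is a local diffeomorphism. Its fibers have bounded
cardinality by the area bound, and $w$ extends over $4D_x$ with $|w|\leq d$. We
pull back $\hat g$ to $\Rcal$, and work over $\{d\gtrsim\eps^{1/2}\}$.

In a tubular neighbourhood of the first sheet, the almost complex structure differs
from that of the normal bundle, with its unitary connection, by $O((1+|A|)|w|)$.
The two sheets are holomorphic for structures which differ by $O(\eps)$. Thus in
the induced metric
\[
|\dbar w|\lesssim(1+|A|)|w|+\eps,\qquad|\mathsf F|\lesssim1+|A|^2 .
\]
Moreover $\Delta\log r_z\lesssim1+|\nabla^\perp\log r_z|^2$. Since $\log d$ is a
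minimum of such functions and a constant, \eqref{eq:theta} gives
$\Delta\log d\lesssim\theta^2/d^2$ in the sense of distributions.

Put $b_0=\frac12\log(1/\eps)$. Choose a concave function $\varphi$, with bounded
second derivative, which is the identity up to $b_0$ and is constant beyond
$b_0+1$. Define
\[
h=\varphi\big(\log(d/|w|)\big).
\]
If $\Delta h_0\leq\kappa_0+\dv V_0$, then
$\Delta\varphi(h_0)\leq\varphi'\kappa_0+\frac14|\varphi''||V_0|^2+\dv(\varphi'V_0)$.
Where $\varphi'\neq0$ we have $\eps d/|w|\lesssim\eps^{1/2}\lesssim\theta$. So
\eqref{eq:log} gives, in the metric $\hat g$,
\begin{equation}\label{eq:h}
\Delta h\leq\kappa+\dv V,\qquad\kappa+|V|^2\lesssim\theta^2 .
\end{equation}

From now on gradients and integrals refer to $\hat g$. Let $\chi_1$ be a cut-off
function of $Q$, equal to $1$ for $Q\leq c_1^2/4$ and to $0$ for $Q\geq c_1^2/2$.
We claim that
\begin{equation}\label{eq:flux}
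\int|\nabla\chi_1|\,(|V|+|\nabla h|)\lesssim1 .
\end{equation}
For two complex lines through the origin, $Q=3|w|^2/d^2$ is constant. Hence where
$\theta$ is below a small constant $c$, we have
$|\nabla\chi_1|+|\nabla h|\lesssim\theta$ on the support of $\nabla\chi_1$, and
\eqref{eq:area} applies. The rest of this support is covered by a bounded number of
discs centered in it. On each of them $|\nabla\chi_1|\lesssim1$, and
$h_*\lesssim1$ because $Q\gtrsim1$ at the center and the second derivatives of the
rescaled graph are bounded. Lemma~\ref{lem:propagation}(1) now proves
\eqref{eq:flux}.

Let $\chi_2$ be $0$ for $d\leq\eps^{1/2}$, be $1$ for $d\geq\eps^{1/4}$, and be
linear in $\log d$ in between. By \eqref{eq:area},
$\int|\nabla\chi_2|^2\lesssim1/b_0$. Apply \eqref{eq:test} with $\chi=\chi_1\chi_2$
and $1\leq b\leq b_0+1$. By \eqref{eq:area}, \eqref{eq:h}, \eqref{eq:flux} and the
Cauchy-Schwarz inequality,
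\[
\int\chi^2|\nabla h_b|^2\lesssim b+b^2\int|\nabla\chi_2|^2\lesssim b .
\]
If $h_*$ exceeds a fixed constant at a pair, then $\chi_1=1$ on the whole disc, by
interpolation. Lemma~\ref{lem:propagation}(2) thus gives
\begin{equation}\label{eq:harnack}
\sup_\Gamma h_*\lesssim\inf_\Gamma h_*+\log(1/s)
\end{equation}
for $2\eps^{1/4}\leq s\leq1/2$ and every connected $\Gamma\subset\Rcal$ over
$\{d\geq s\}$ on which $h_*$ exceeds this constant.

We now choose the scales. The diameter of $C_j$ is bounded below and the
cardinality of $Z$ is bounded. So there is a point $x_0$ over $C_j$ with
$\dist(u(x_0),C)\geq\delta/2$ and $d(x_0)\gtrsim\delta$. Pass to a subsequence
such that $Z$ converges to a finite set $Z_\infty$, and such that each of the
following numbers is moderate or negligible: the distances between points of $Z$,
and the values of $d$ at the centers of the discs which cover $\{\theta\geq c\}$.
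We may also assume that each pair in $\Rcal$ over $x_0$ either has
$h_*\lesssim\log(1/\delta)$ or has $h_*/\log(1/\delta)\to\infty$. In the second
case call the pair \emph{close}. No close pair has its second point over $C$.

Fix $K\geq2$ such that $\delta^K$ is much smaller than the moderate numbers just
listed. Choose a negligible $r$, decaying so slowly that $\ell=\log(1/r)$ is of
smaller order than $b_0$, than the values of $h_*$ at the close pairs, and than
$\log(1/a)$ for each negligible number $a$ in the list. The number of dyadic scales
available for $r$ tends to infinity, so we may also require
$\mu\{r/4\leq d\leq400r\}\to0$. Keep one point from each group of negligibly close
points of $Z$, and let $d'$ be the distance from the points kept.

On $\{r\leq d'\leq\delta^K\}$ we have $d'/d\to1$ and $\theta<c$. So $d'$ has no
critical point there, and this part of $\widehat\Sig$ is a union of annuli. Let
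$\Sig'$ be the component of $\{d'\geq r\}$ which contains $x_0$. It follows that
$\Sig''=\Sig'\cap\{d'\geq\delta^K\}$ is connected.

By \eqref{eq:harnack}, a pair over $\Sig'$ at which $h_*$ exceeds a large multiple
of $\ell$ can be continued along every path in $\Sig'$, and $h_*$ changes by at
most a bounded factor. Call \emph{close} all the continuations of the close pairs
over $x_0$. Continuing back to $x_0$, we obtain the following.
\begin{itemize}
\item The close pairs form a finite covering space of $\Sig'$, possibly empty, on
which $h_*/\ell\to\infty$ uniformly. Hence $w$ and each of its derivatives are
$O(r^N)$ for all $N$. None of these pairs involves $C$.
\item All other pairs over $\Sig'$ have $h_*\lesssim\ell$.
\item Those among the latter which lie over $\Sig''$ have
$h_*\lesssim\log(1/\delta)$. Here \eqref{eq:harnack} is used with $s=\delta^K/2$.
\end{itemize}
By the first two statements and the triangle inequality, two sheets of $\Sig'$
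which are close to each other are close to the same sheets.\\

\noindent{\bf Reduction 3.} We merge the close sheets and fill in the holes. For
$x\in\Sig'$, consider the sheet through $x$ and all sheets close to it. Near $u(x)$
let $\phi$ be the average of their functions $\frac12\dist^2$. It differs from the
function of the sheet through $x$ by $O(r^N)$ in every $C^k$, for all $N$. Let
$\mathsf P$ be the projection onto the eigenspaces of the Hessian of $\phi$ which
belong to its four eigenvalues near $1$. For a single sheet, $\mathsf P\nabla\phi$
vanishes transversely along that sheet. So in general its zero set is a graph over
$D_x$ of $C^1$ norm $O(r^N)$.

These graphs define an immersion $u':\Sig'\to M$, under which close sheets have the
same image. Restrict $u'$ to $\{d'\circ u'\geq2r\}$, and identify points which lie
on close sheets and have the same image. Since the close pairs form a covering
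space, the quotient map is a finite covering of a compact connected oriented
surface $S'$ with boundary. In particular the genus of $S'$ is at most that of
$C_j$.

On $\{2r\leq d'\leq100r\}$ we have $\theta\to0$. After rescaling, each component of
$S'$ in this region is therefore $o(1)$-close in $C^1$ to an $m$-fold cover of an
annulus in a complex line, with $m$ bounded. Interpolate to this exact cover. Then
close it up with a disc $\zeta\mapsto(\zeta^m,a\chi(\zeta)\zeta,0)$, where $\chi$
is a cut-off function equal to $1$ near $0$, and $a>0$ tends to zero. This disc is
immersed and its tangent planes are $o(1)$-close to complex lines. Since
$\dim M=6$, a negligible $C^1$ perturbation makes the resulting closed surface
embedded. We obtain connected surfaces $S_j\subset M$ of bounded genus and area
with the following properties.
\begin{itemize}
\item[(i)] The angle between the tangent planes of $S_j$ and $J$-complex lines
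tends to zero uniformly. Its $L^2$ norm is negligible, since the modified regions
have area $\lesssim r^2$.
\item[(ii)] $S_j$ lies within $2\delta$ of $C$, and its area in a ball of radius
$s\geq\delta$ is $\lesssim s^2$.
\item[(iii)] Every loop in $S_j$ of diameter at most $\delta^{K+1}$ lies in a disc
in $S_j$ of diameter $\lesssim\delta^K$. Indeed, the components of
$S_j\cap\{d'\leq\delta^K\}$ are discs, and where $d'\geq\delta^K/2$ the surface is
locally a graph on a scale $\gtrsim\delta^K$.
\item[(iv)] Let $B$ be a box whose closure misses $Z_\infty$ and in which $C$ is a
single graph. Then $S_j\cap B$ consists of graphs, whose distances from one another
and from $C$ are moderate.
\end{itemize}
To see (iv), note that the curvature is bounded in $B$, so the sheets there converge
smoothly to $C$. The pairs in question lie over $\Sig''$ and are not close. By
lemma~\ref{lem:propagation}(1), $h\lesssim\log(1/\delta)$ at some point of any
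disc of fixed size.

\begin{proof}[Proof of proposition~\ref{prop:reduction}]
By (i), $S_j$ with its induced conformal structure is holomorphic for continuous
almost complex structures which converge uniformly to $J$. Gromov compactness holds
in this generality \cite[theorem 1.1]{IS}. A subsequence thus converges to a stable
$J$-holomorphic map $u_\infty$ with image in $C$. It is not constant, because
$\omega$ is positive on $S_j$ and exact on small balls. Its Chern number is
non-positive. So it is of the form $u_{x_\infty}$ in one of our charts, and
$\dim X\leq n$ by \eqref{eq:F}. Choose a window whose box is as in (iv).

By a degree argument, $S_j$ has marked points, converging to those of $u_\infty$,
at which $\mathsf s=0$. So $S_j$ is parametrized by maps
$v_j:\Sig_{\sigma_j}\to M$ which converge uniformly to $u_\infty$. Since
$|\dbar_Jv_j|\leq o(1)|dv_j|$, lemma~\ref{lem:chart}(2) bounds $\|dv_j\|_8$. By
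(i), $\|\dbar_Jv_j\|_2$ is negligible, and by interpolation so is
$\|\dbar_Jv_j\|_4$. The same lemma then gives $x_j\to x_\infty$ such that
$|F(x_j,J)|$ and $\|v_j-u_{x_j}\|_{1,4}$ are negligible. Now (2) and (3) follow
from (ii) and (iv).

Suppose that some $|t_i|$ is negligible along a subsequence. By the uniform H\"older
bound, the image of the circle $|z|=|w|$ in that neck has negligible diameter. By
(iii) it bounds a small disc in $S_j$. One side of the node is then a tree of
spheres on which $u_\infty$ is constant. This contradicts stability.
\end{proof}

\section{Transversality for approximate curves}\label{sec:transversality}
Let $\gamma_{\alpha,i}$, for multi-indices $\alpha$ and $1\leq i\leq q'$, be
independent random variables, uniformly distributed in $[-1,1]$. Set
\[
W(p)=\sum_{\alpha,i}\gamma_{\alpha,i}\,4^{-|\alpha|}\,p^\alpha\,\Upsilon_i(p),
\qquad p\in M\subset\R^q.
\]
In this section we consider families
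\begin{equation}\label{eq:family}
J_\tau=J\big(Y_\tau+c(\tau)W\big),\qquad\tau\in[0,1]^k .
\end{equation}
Here $Y_\tau$ is a smooth family in a finite dimensional space of analytic sections,
$c(\tau)>0$ is smooth, and $\|Y_\tau+c(\tau)W\|_{C^0}$ is bounded by a constant
less than $1$ for all $\tau$ and $W$. All these structures are analytic with
uniform bounds.

Fix a window and an integer $m\geq1$. A tuple $(x_1,\dots,x_m)$ is called
\emph{$\rho$-separated} for $J$ if all $(x_i,J)$ lie in $\Ucal$, all their gluing
parameters have modulus at least $\rho$, and all the sheets of
$u_{x_1},\dots,u_{x_m}$ together have mutual distances at least $\rho$. Write
$\mathbf F=(F(x_1,J_\tau),\dots,F(x_m,J_\tau))\in\R^{nm}$.

\begin{prop}\label{prop:volume}
There is $K$ such that, for all small $\rho$ and all $\epsilon>0$, the expected
Lebesgue measure of
\[
\big\{(\tau,x_1,\dots,x_m)\ \big|\ (x_1,\dots,x_m)\text{ is $\rho$-separated for }
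J_\tau,\ |\mathbf F|\leq\epsilon\big\}
\]
is at most $\rho^{-K}\epsilon^{nm}$.
\end{prop}
\begin{proof}
Fix $(\tau,x_1,\dots,x_m)$, and differentiate $\mathbf F$ in the variables
$\gamma_{\alpha,i}$ with $|\alpha|\leq K_1\log(1/\rho)$. By
lemma~\ref{lem:surjective} below and the Cauchy-Binet formula, whenever the tuple
is $\rho$-separated one of the $nm\times nm$ minors is at least $\rho^{K_2}$ in
modulus. The number of minors is bounded by a power of $\log(1/\rho)$.

Fix one minor and freeze the other variables. Cut $[-1,1]^{nm}$ into cubes whose
side is a small multiple of $\rho^{K_2}$. The first and second derivatives of
$\mathbf F$ are bounded. So on a cube which contains a point where the tuple is
separated and the minor is large, $\mathbf F$ is defined and injective, with
Jacobian at least $\rho^{K_2}/2$. The part of such a cube on which
$|\mathbf F|\leq\epsilon$ has measure $\lesssim\rho^{-K_2}\epsilon^{nm}$. Sum over
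the cubes and the minors, and apply Fubini's theorem.
\end{proof}

\begin{lem}\label{lem:surjective}
There is $K_1$ such that, for small $\rho$, any $\rho$-separated tuple and any unit
covector $\phi$ on $\R^{nm}$, we have
$|\partial(\phi\circ\mathbf F)/\partial\gamma_{\alpha,i}|\geq\rho^{K_1}$ for some
$(\alpha,i)$ with $|\alpha|\leq K_1\log(1/\rho)$.
\end{lem}
\begin{proof}
Write $\phi=(\phi_1,\dots,\phi_m)$ and assume that $|\phi_1|\gtrsim1$. The
linearized equations at $u_{x_i}$ are
$(\xi,\dot e)\mapsto(D\xi-\dot e,d\lambda(\xi))$, where $D$ is a real
Cauchy-Riemann operator. They are uniformly invertible. So there are a bounded
$\eta_i\in L^{4/3}$ and a covector $\phi_i'$ such that
\[
\phi_i\big(\dot e,d\mathsf s(\xi)\big)=\langle\eta_i,D\xi-\dot e\rangle
+\phi_i'\big(d\lambda(\xi)\big)\qquad\text{for all }\xi,\dot e.
\]
Taking first $\xi=0$, and then $\xi$ supported near a marked point, we get
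$\|\eta_1\|_{4/3}\gtrsim1$. Moreover $D^*\eta_i=0$ away from the marked points and
the evaluation points, where $\eta_i$ has at most simple poles.

The derivative of $\phi\circ\mathbf F$, when $W$ is varied in the direction
$\sum G_i\Upsilon_i$, is obtained by pairing the $\eta_i$ with the variation of the
equations. It thus has the form $\Phi(G)$, where $\Phi$ is an $\R^{q'}$-valued
measure on $M$ of bounded mass. Let $v_1,v_2,\dots$ be all the sheets, with $v_1$ a
sheet of $u_{x_1}$. For $G$ supported in $B$,
\[
\Phi(G)=\sum_\nu\int_D a_\nu(\zeta)\cdot G(\zeta,v_\nu(\zeta))\,d\zeta .
\]
Here $|a_\nu|$ is comparable to the modulus of the corresponding $\eta_i$ on that
sheet, since every anti-linear map from a complex line to $T_pM$ extends to a
symmetric anti-linear endomorphism \cite[lemma 3.2.2]{MS}. The functions $v_\nu$
and $\eta_i$ solve analytic elliptic systems over $B$. So $v_\nu$ and $a_\nu$
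extend holomorphically, with uniform bounds, to a fixed complex neighbourhood of
the closure of $D/2$.

We next bound $a_1$ from below. Give the domain of $u=u_{x_1}$ a conformal metric
which is cylindrical on the necks. Its area is $\lesssim\log(1/\rho)$. Multiply
$\eta_1$ by the canonical section of the divisor of marked and evaluation points.
This gives a continuous section $\tilde\eta$, with $\sup|\tilde\eta|$ bounded below
by a power of $\rho$, which solves a real Cauchy-Riemann equation. The zeroth order
term of this equation and the curvature are bounded, and on the necks they are
$\lesssim|du|$ and $\lesssim|du|^2$ respectively. By \eqref{eq:log}, the function
$h=-\log(|\tilde\eta|/\sup|\tilde\eta|)$ satisfies $\Delta h\leq\kappa+\dv V$,
with $\kappa+|V|^2$ bounded both pointwise and in $L^1$. Then \eqref{eq:test} with
$\chi=1$ gives $\int|\nabla h_b|^2\lesssim b$. By lemma~\ref{lem:propagation}, the
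mean of $h$ on any disc of fixed size is $\lesssim\log(1/\rho)$. Hence
$\sup_{D/2}|a_1|$ is bounded below by a power of $\rho$.

Consider the function
\[
G(\zeta,v)=a_1(\zeta)\prod_{\nu\neq1}|v-v_\nu(\zeta)|^2 ,
\]
which vanishes on all sheets but the first. On the first sheet, $a_1\cdot G$ is the
product of the non-negative functions $|a_1|^2$ and $|v_1-v_\nu|^2$. The logarithm
of the modulus of each complexified factor is plurisubharmonic, bounded above, and
$\gtrsim\log\rho$ somewhere on $D/2$. Its mean over a fixed complex ball is
therefore $\gtrsim\log\rho$, and the same holds for the product. By the two
constants theorem, there are $K_3$ and $\zeta_0\in D/2$ such that
\[
a_1(\zeta_0)\cdot G(p_0)\geq\vartheta:=\rho^{K_3},\qquad p_0=(\zeta_0,v_1(\zeta_0)).
\]

It remains to replace $G$ by a polynomial. Extend $G$ by composing with $\Pi$. It is
holomorphic and bounded on a complex ball of fixed radius $r_1$ about $p_0$. Let
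$G_d$ be its Taylor polynomial of degree $d$, and let $B'$ be the real ball of
radius $r_1/2$ about $p_0$. Cauchy's estimates give
$|G_d-\mathbf 1_{B'}G|\lesssim(2|p-p_0|/r_1)^d$ for all real $p$. Put
$\varpi=(1-|p-p_0|^2/4)^{\varkappa d}$, for a large fixed integer $\varkappa$. Then
\[
|\varpi G_d-\mathbf 1_{B'}\varpi G|\lesssim e^{-d}\quad\text{on }M.
\]
Take $d=\lceil4\log(1/\vartheta)\rceil$. The integrand of
$\Phi(\mathbf 1_{B'}\varpi G)$ is non-negative, and it is at least $\vartheta/4$ on
a disc of radius $\gtrsim\vartheta$. Hence $\Phi(\varpi G_d)\gtrsim\vartheta^3$.
The polynomial $\varpi G_d$ has degree $\lesssim\log(1/\rho)$, and the sum of the
moduli of its coefficients is at most a power of $1/\rho$. One of its monomials
thus gives the required derivative.
\end{proof}

\begin{thm}\label{thm:analytic}
For almost every $W$, all members of the family \eqref{eq:family} satisfy (a) of
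theorem~\ref{thm:main}. If $k<2N_M$, they also satisfy the finiteness statement in
(b).
\end{thm}

The proof uses the following proposition, which is established in the next section.

\begin{prop}\label{prop:arc}
In the situation of proposition~\ref{prop:reduction}, suppose that $J$ is analytic.
Then there is $K\geq1$ with the following property. For every $N$ there is a
continuous path $x(\delta)$ in $X$, defined for all small $\delta>0$ and tending to
$x_\infty$, such that $|F(x(\delta),J)|\leq\delta^N$, all $|t_i|\geq\delta^K$, the
sheets of $u_{x(\delta)}$ have mutual distances at least $\delta^K$, and their
distances from $C$ lie in $[\delta^K,\delta^{1/2}]$.
\end{prop}

\begin{proof}[Proof of theorem~\ref{thm:analytic}]
Fix a window of a chart with $\dim X\leq n$, and let $m=k+1$. Call $\rho$
\emph{$N$-bad} if, for some $\tau$, there are connected sets
$\Gamma_0,\dots,\Gamma_k\subset X$ of diameter at least $\rho$ such that:
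\begin{itemize}
\item $|F(\cdot,J_\tau)|\leq\rho^N$ on each $\Gamma_i$;
\item each $\Gamma_i\times\{J_\tau\}$ has distance at least $\rho$ from the
complement of $\Ucal$;
\item every point of $\prod\Gamma_i$ is $2\rho$-separated for $J_\tau$.
\end{itemize}
Put $\epsilon=\rho^{N+2}$. By the Lipschitz bounds of lemma~\ref{lem:chart}, the
points of the $\epsilon$-neighbourhood of $\{\tau\}\times\prod\Gamma_i$ are then
$\rho$-separated and satisfy $|\mathbf F|\lesssim\rho^N$. This neighbourhood has
measure
\[
\gtrsim\epsilon^k\big(\rho\,\epsilon^{\dim X-1}\big)^m\geq\rho^m\epsilon^{nm-1}.
\]
By proposition~\ref{prop:volume} and Markov's inequality, this happens only on an
event of probability $\lesssim\rho^{N-K'}$, with $K'$ independent of $N$. Fix
$N_0>K'$. By the Borel-Cantelli lemma, almost surely only finitely many of the
numbers $\rho=2^{-i}$ are $N_0$-bad. There are countably many windows, so almost
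surely this holds for each of them, with its own $N_0$. Fix such a $W$.

Suppose that (a) fails for $J=J_\tau$. Take the window of
proposition~\ref{prop:reduction}, and a path from proposition~\ref{prop:arc} with
$N\geq N_0(4K)^{2k+3}$. For small $\rho$ define $\delta$ by
$\rho=\delta^{(4K)^{2k+3}}$, and set
\[
\delta_{(i)}=\delta^{(4K)^i},\qquad
\Gamma_i=x\big([\delta_{(2i+1)},\delta_{(2i)}]\big),\qquad i=0,\dots,k.
\]
The distances of the sheets from $C$ are at least $\delta_{(i)}^K$ at parameters
above $\delta_{(i)}$, and at most $\delta_{(i)}^{2K}$ at parameters below
$\delta_{(i+1)}$. Hence the points of $\prod\Gamma_i$ are $2\rho$-separated. By the
same inequalities and the Lipschitz bound, $\Gamma_i$ has diameter
$\gtrsim\delta_{(2i+1)}^{2K}$, which is much larger than $\rho$. So every small
$\rho$ is $N_0$-bad. This contradiction proves (a).

Now let $k<2N_M$. A $J_\tau$-curve of negative Chern number is a zero $x$ of $F$ in
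a chart without nodes and with $\dim X\leq n-2N_M$, and it has a window with a
single sheet. For $m=1$ and a fixed small dyadic $\rho$, the set in
proposition~\ref{prop:volume} then contains a neighbourhood of $(\tau,x)$ of radius
$\gtrsim\epsilon$. Its measure is $\gtrsim\epsilon^{k+\dim X}\geq\epsilon^{n-1}$,
for all small $\epsilon$. By Fatou's lemma this has probability zero. So almost
surely no member of the family has a curve of negative Chern number.

Suppose finally that $c_1(M).\beta=0$ and that $\Mod_g(M,\beta;J_\tau)$ is
infinite. A sequence of distinct elements converges to a stable map, with image
$C$. The Chern numbers of the components of $C$ are non-negative, and a combination
of them with positive coefficients vanishes. So they are all zero, and $C$ is
finitely rigid. Taking $J'=J_\tau$ in definition~\ref{defn:rigid}, we see that all
but finitely many curves in the sequence are components of $C$. This is impossible.
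\end{proof}

\section{Expansion near multiple covers}\label{sec:expansion}
In this section we prove proposition~\ref{prop:arc}. Write $u_j=u_{x_j}$, and let
$u_\infty:\Sig_\infty\to M$ be the limit. Away from the nodes the convergence is
smooth. The word \emph{definable} refers to the structure $\R_{an,\exp}$, generated
by the restricted analytic functions and the exponential. It is o-minimal
\cite{vdDM}. In particular, every point in the closure of a definable set is the
limit of a continuous definable path in that set, and definable functions of one
variable are piecewise monotone \cite{vdD}. We will approximate the $u_j$, to any
given order in $\delta$, by the members of one definable family of maps.

Fix a point $o\in\Sig_\infty$ and let $p=u_\infty(o)$. Choose analytic coordinates
$M\supset U_p\to\CC^3$ centered at $p$, in which $J$ is standard at the origin. On
the domain we use the holomorphic coordinates $(z,w)$ if $o$ is a node, and a
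holomorphic coordinate $z$ along the fibers otherwise.

\begin{lem}\label{lem:first}
There are $c>0$, a function $U(a;\cdot)$ which is real analytic in the coordinates
near $o$ and in a finite dimensional parameter $a$, and a sequence
$a_j\to a_\infty$, such that $U(a_\infty;o)=0$ and
$|u_j-U(a_j;\cdot)|\lesssim\delta^c$ on a fixed neighbourhood of $o$.
\end{lem}
\begin{proof}
Let $\iota:\widetilde C\to C$ be the normalization, which is an analytic map. Let
$b_1,\dots,b_l$ be the preimages of $p$, and let $S\subset C$ consist of $p$ and the
singular points. By the Riemann-Roch theorem there are meromorphic functions
$g=(g^1,\dots,g^l)$ on $\widetilde C$ which vanish over $S$, such that $g^i$ has a
simple zero at $b_i$ and vanishes to order at least two at the other $b_{i'}$. We
may assume that their poles are simple, and avoid the images under $u_\infty$ of
the nodes and of the points where $du_\infty=0$. The map
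$(\zeta_1,\dots,\zeta_l)\mapsto\sum_ig(\zeta_i)$ is a local biholomorphism at
$(b_1,\dots,b_l)$. So the formula
\[
I\Big(\sum_ig(\zeta_i)\Big)=\sum_i\iota(\zeta_i)
\]
defines a real analytic germ $I:(\CC^l,0)\to(\CC^3,0)$, and $I\circ g=\iota$ near
each $b_i$.

By the \L ojasiewicz inequalities for the subanalytic set $C$ \cite{BM}, there are
$K_0\geq1$ and $c'>0$ such that the following hold for small $r$. Outside the
$r/2$-neighbourhood of $S$, the nearest point projection $\pi$ onto $C$ is defined
up to distance $r^{K_0}$, and away from the poles the first two derivatives of
$g\circ\pi$ are at most $r^{-K_0}$. Within distance $3r$ of $S$ we have
$|g|\leq r^{c'}$. Take $r=\delta^{1/2K_0}$ and set
\[
\psi_j=\big(\chi\cdot(g\circ\pi)\big)\circ u_j ,
\]
where $\chi$ vanishes within distance $r$ of $S$, equals $1$ beyond distance $2r$,
and has gradient $\lesssim1/r$.

The differential of $g\circ\pi$ is complex linear along $C$, and $u_j$ is within
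$3\delta$ of $C$. Together with the energy bound in
proposition~\ref{prop:reduction}(2), this gives, away from the poles,
\[
\|\dbar\psi_j\|_2\lesssim\delta r^{-K_0}+r^{c'},\qquad
\|\dbar\psi_j\|_4\lesssim r^{-K_0}.
\]
On a fixed disc around a pole of a component $\psi$ of $\psi_j$, the function
$1/\psi$ converges in $C^1$ to a holomorphic coordinate, and its $\dbar$ is
$O(\delta)$. Changing it by $O(\delta)$ in $W^{1,4}$, we make $\psi$ meromorphic on
a smaller disc, with one simple pole. By interpolation, there are now $p'>2$ and
$c>0$ with $\|\dbar\psi_j\|_{p'}\lesssim\delta^c$.

Let $\mathfrak D$ be a sum of holomorphic sections of the family $\Sig_\sigma$,
through smooth points away from $o$ and from the poles, with
$\Ht^1(\Sig_\infty,\mathcal O(\mathfrak D))=0$. As in lemma~\ref{lem:chart}, the
operator $\dbar$ on $\mathcal O(\mathfrak D)$ has a uniformly bounded right inverse
$L^{p'}\to W^{1,p'}$. So away from $\mathfrak D$, each component of $\psi_j$ is
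within $O(\delta^c)$ of a meromorphic function, whose poles are bounded by
$\mathfrak D$ plus the divisor $\mathfrak q_j$ of the poles above.

The spaces $\Ht^0(\Sig_\sigma,\mathcal O(\mathfrak D+\mathfrak q))$ form a
holomorphic vector bundle over the space of pairs $(\sigma,\mathfrak q)$, because
$\Ht^1$ vanishes. A local frame consists of functions which are holomorphic on the
total space near $o$. Let $a$ consist of $\sigma$, the divisors $\mathfrak q$, and
the coefficients of the $l$ functions in such frames. Let $U(a;\cdot)$ be the
composition of these functions with $I$. The parameters $a_j$ converge, because
$\psi_j\to g\circ u_\infty$ away from the poles. Near $o$ we have
$I\circ\psi_j=\pi\circ u_j$ where $\chi=1$, and elsewhere both $I\circ\psi_j$ and
$u_j$ are $O(r+r^{c'})$. This proves the lemma, after decreasing $c$.
\end{proof}

We now improve the order of approximation. We describe the case of a node. At a
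smooth point one omits $w$, $L$ and $t$ throughout. Rescale $z$ and $w$ so that a
small neighbourhood of $o$ becomes $\{|z|,|w|\leq1\}$, with fibers $A_t$. The
Cauchy-Riemann equation for $\xi:A_t\to\CC^3$ reads
\[
\Ncal(\xi):=\bar D\xi+\mathsf A(\xi)\,\bar D\bar\xi=0,\qquad
\bar D=\bar z\,\partial_{\bar z},
\]
where $\mathsf A$ is an analytic matrix function with $\mathsf A(0)=0$.

Put $L=\log|z|^2$ and $t'=t\log|t|^2$. For $R\geq2$ let $\Xcal_R$ be the Banach
space of formal series
\[
\sum c\;z^iw^k\bar z^{\,i'}\bar w^{\,k'}L^m,\qquad
m\leq\min(i,k)+\min(i',k'),
\]
with the norm $\sum|c|\,(1+|i-k|)(1+|i'-k'|)\,m!\,R^m$. Define $\Ycal_R$ in the
same way, but omit the factor $1+|i'-k'|$ and require the inequality for $m$ to be
strict when $i'=k'$. These spaces have the following properties.

\begin{itemize}
\item[(P1)] On $A_t$, each monomial is a monomial in $z$, $w$, $tL$ and their
conjugates, and $|tL|\leq|t'|$. So for small $t$ the elements of $\Xcal_R$ define
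$C^1$ functions on $A_t$. Where $|z|,|w|\leq1/2$ they are restricted analytic
functions of $(z,w,tL)$.
\item[(P2)] Multiplication by a series in $\Xcal_R$ without logarithms is bounded
on $\Xcal_R$ and on $\Ycal_R$. Multiplication by a series in $\Ycal_R$ without
logarithms maps $\Xcal_R$ boundedly to $\Ycal_R$. A product of at most $\nu$
factors, one in $\Ycal_R$ and the others in $\Xcal_R$, is bounded in
$\Ycal_{R/\nu}$. The bound on the norm follows from
$(\sum m_i)!\leq\nu^{\sum m_i}\prod m_i!$. The condition on $m$ is preserved
because $\min$ is superadditive, and strictly so when two factors have opposite
signs of $i'-k'$.
\item[(P3)] The operator $\bar D$ acts as $(i'-k')+\partial_L$. It maps $\Xcal_R$
to $\Ycal_R$, and has a right inverse $T$ of norm at most $4R$. For $i'\neq k'$ one
uses a geometric series, since $\|\partial_L\|\leq1/R$. For $i'=k'$ one integrates
in $L$.
\item[(P4)] On $|z|=1$ we have $w=t\bar z$ and $L=0$. On $|w|=1$ we have
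$z=t\bar w$ and $tL=t'$. Hence $\Hcal$ defines a bounded projection of $\Xcal_R$
onto the closed span $\mathfrak h$ of the $z^i$ and the $w^k$, which depends
analytically on $(t,t')$, regarded as independent small variables.
\end{itemize}

The boundary data $\varphi_j=\Hcal u_j$ converge in $\mathfrak h$.

\begin{lem}\label{lem:second}
Given $N$, if the neighbourhood of $o$ is small enough, there is an analytic map
$\Xi(\varphi,a,t,t')$ with values in $\Xcal_2$, defined for $\varphi\in\mathfrak h$
and $(a,t,t')$ near $(a_\infty,0,0)$, such that
$|\Xi(\varphi_j,a_j,t_j,t_j')-u_j|\lesssim\delta^N$ on $A_{t_j}$.
\end{lem}
\begin{proof}
The difference $\eta^*=u_j-U(a_j)$ is $O(\delta^c)$, and it is bounded in $C^2$ for
the cylindrical metric. The neck has length $\lesssim\log(1/\delta)$, so
$\|d\eta^*\|_2\lesssim\delta^{c/3}$. Also $\|d\eta^*\|_4$ is bounded in the metric
of $A_t$. After decreasing $c$, by an amount which does not depend on the
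neighbourhood, we have $\|\eta^*\|_{1,3}\lesssim\delta^c$. Choose an integer
$\nu\geq2$ with $c\nu\geq N$.

Write $\Ncal(U+\eta)=\Ncal(U)+\Lcal\eta+\Qcal(\eta)$, where $U=U(a)$ and
\[
\Lcal=\bar D+\Bcal,\qquad
\Bcal\eta=\mathsf A(U)\bar D\bar\eta+\big(d\mathsf A(U)\eta\big)\bar D\bar U .
\]
Let $\Qcal_\nu$ be the Taylor polynomial of $\Qcal$ of degree $\nu$. Starting from
$\eta_0=0$, define $\eta_1,\dots,\eta_\nu$ by
\begin{equation}\label{eq:iteration}
\Lcal\eta_{i+1}=-\Ncal(U)-\Qcal_\nu(\eta_i),\qquad
\Hcal\eta_{i+1}=\varphi-\Hcal U .
\end{equation}
Put $R_i=2\nu^{\nu-i}$. The series $U$ has no logarithms, and its norm is as small
as we like if the neighbourhood is small and $a$ is near $a_\infty$. By
(P2)--(P4) we may thus assume that $(1-\Hcal)T\Bcal$ has norm at most $1/2$ on
every $\Xcal_{R_i}$. The problem $\Lcal\eta=y$, $\Hcal\eta=\varphi'$ is then solved
by the unique solution of
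\[
\eta=\varphi'+(1-\Hcal)T(y-\Bcal\eta).
\]
By (P2), $\Qcal_\nu$ maps $\Xcal_{R_i}$ to $\Ycal_{R_{i+1}}$. So
$\eta_i\in\Xcal_{R_i}$ depends analytically on $(\varphi,a,t,t')$. Set
$\Xi=U+\eta_\nu$.

We estimate the error on the annulus $A_{t_j}$ itself. For this we regard
$\Ncal$, $\Lcal$ and $\Qcal$ as $(0,1)$-forms, by multiplying them by
$d\bar z/\bar z$. Since $U$ is small, lemma~\ref{lem:neck} gives
$\|\eta\|_{1,3}\lesssim\|\Lcal\eta\|_3$ whenever $\Hcal\eta=0$. The form
$\Ncal(u_j)$ is negligible, and
\[
\|\Qcal(\eta^*)-\Qcal_\nu(\eta^*)\|_3\lesssim\delta^{c(\nu+1)},\qquad
\|\Qcal_\nu(\eta)-\Qcal_\nu(\eta^*)\|_3\lesssim\delta^c\|\eta-\eta^*\|_{1,3}
\]
for $\|\eta\|_{1,3}\lesssim\delta^c$. By \eqref{eq:iteration} and induction,
$\|\eta_i-\eta^*\|_{1,3}\lesssim\delta^{c(i+1)}$ for $i\leq\nu$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop:arc}]
Choose $K$ such that the moderate quantities in
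proposition~\ref{prop:reduction} are at least $\delta_j^{K-1}$. We may assume that
$N>K$. Let $N'$ be much larger than $N+K$. Apply lemma~\ref{lem:second} with
exponent $N'$ at every point of $\Sig_\infty$. Select finitely many of the resulting
pieces $A^\alpha$, whose inner parts $\{|z|,|w|<1/2\}$ cover $\Sig_\infty$ and
hence the nearby fibers. Let $\varphi=(\varphi^\alpha)$ be the list of their
boundary data. Let $a$ now denote the list of all the finite dimensional
parameters, including $\sigma$ and the variables $t_i'$.

We first reduce $\varphi$ to finitely many parameters. Along the boundary circles
of $A^\alpha$, express the maps $\Xi^{\alpha'}(\varphi^{\alpha'},a)$ in the target
coordinates of $A^\alpha$. Patch them with a fixed smooth partition of unity on the
circles, subordinate to the inner parts, and apply $\Hcal$. Call the result
$\Kcal(\varphi,a)^\alpha$. The circles avoid the nodes. On them $tL$ is equal either
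to $t\log|z|^2$ with $z$ bounded away from zero, or to $t'-t\log|w|^2$ with $w$
bounded away from zero. So by (P1) the patched function depends analytically on
$(\varphi,a)$, with values in $C^4$. The Fourier projection from $C^2$ to
$\mathfrak h$ is bounded. Hence $\Kcal$ is analytic near the limit of
$(\varphi_j,a_j)$, and its derivative in $\varphi$ is compact. By
lemma~\ref{lem:second} and interpolation between $C^0$ and $C^4$,
\[
\varphi_j-\Kcal(\varphi_j,a_j)=O(\delta^{N'/2}).
\]
The derivative of $\varphi-\Kcal(\varphi,a)$ at the limit is Fredholm of index zero.
It becomes invertible after adding an operator $\mathsf B$ of finite rank. For $y$
in the image of $\mathsf B$, let $\varphi(a,y)$ be the local solution of
\[
\varphi-\Kcal(\varphi,a)+\mathsf B\varphi=y .
\]
It is analytic in the finite dimensional variable $b=(a,y)$. The points
$b_j=(a_j,\mathsf B\varphi_j)$ converge to some $b_\infty$, and
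$\varphi(b_j)-\varphi_j=O(\delta^{N'/2})$.

Now impose the definable relations $t_i'=t_i\log|t_i|^2$. Patch the maps
$\Xi^\alpha(\varphi^\alpha(b),a)$ in $\R^q$, with a definable $C^2$ partition of
unity on the total space subordinate to the inner parts, and compose with $\Pi$. By
(P1) this gives a definable family of maps $v(b):\Sig_\sigma\to M$. As
$b\to b_\infty$ they converge to $u_\infty$ uniformly, and in $C^1$ away from the
nodes.

The difference $v(b_j)-u_j$ is $O(\delta^{N'/2})$, and it is bounded in $C^2$ for
the cylindrical metric. So its derivative is $O(\delta^{N'/4})$ in that metric, and
$O(\delta^{N'/4-K})$ in the metric induced from the total space, which we may take
to be definable. Therefore, for large $j$, the point $(b_j,\delta_j)$ lies in the
definable set of pairs $(b,\delta)$, $\delta>0$, such that:
\begin{itemize}
\item all $|t_i|\geq\delta^K$, and
$\sup|\dbar_Jv(b)|+|\mathsf s(v(b))|\leq\delta^{N+1}$;
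\item the sheets of $v(b)$ in $B$ have mutual distances at least $2\delta^K$, and
their distances from $C$ lie in $[2\delta^K,\frac12\delta^{1/2}]$.
\end{itemize}
The closure of this set contains $(b_\infty,0)$. By curve selection and
monotonicity, the set contains a continuous path $(b(\delta),\delta)$, defined for
all small $\delta>0$, with $b(\delta)\to b_\infty$. Let $x(\delta)$ be the point of
$X$ which lemma~\ref{lem:chart}(2) assigns to $v(b(\delta))$. It depends
continuously on $\delta$ and tends to $x_\infty$. Both $F(x(\delta),J)$ and
$u_{x(\delta)}-v(b(\delta))$ are $O(\delta^{N+1})$, so $x(\delta)$ has all the
required properties.
\end{proof}

\section{Smooth families of almost complex structures}\label{sec:smooth}
\begin{proof}[Proof of theorem~\ref{thm:main}]
Write $J_\tau=J(Y_\tau)$. Let $\{\chi_i\}$ be a locally finite partition of unity
on $P-P_0$ with compact supports. Embed $P$ in a Euclidean space, write $Y_\tau$ as
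a combination of the $\Upsilon_l$ with smooth coefficients, and approximate these
coefficients by polynomials in $(\tau,p)$. This gives families $Y^i_\tau$,
arbitrarily $C^\infty$-close to $Y_\tau$, each with values in a finite dimensional
space of analytic sections. Set
\[
Y_\tau'=Y_\tau+\sum_i\chi_i(\tau)\big(Y^i_\tau-Y_\tau+c_iW\big),\qquad c_i>0 .
\]
If the approximations improve, and the $c_i$ decrease, fast enough, the sum
converges in $C^\infty(P\times M)$ and is as small as we like, uniformly in $W$. It
vanishes over $P_0$. The set $P-P_0$ is covered by countably many closed cubes, on
each of which $J(Y'_\tau)$ is of the form \eqref{eq:family}. By
theorem~\ref{thm:analytic}, almost every $W$ gives a family with the required
properties.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor:main}]
Zhang \cite[theorem 1.1]{Z} proved that for every $J$ there is a constant $K$ such
that a $J$-curve of area $E$ has genus at most $(KE/2\pi-1)^2$. So a structure which
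satisfies (a) and the finiteness statement in (b) lies in $\Jcal_{fin}$.

Let $k<2N_M$. A continuous map $S^{k-1}\to\Jcal_{fin}$ extends to a continuous map
$\tau\mapsto J(Y_\tau)$ of the ball into $\Jcal$. On the open ball take a locally
finite partition of unity $\{\chi_i\}$, whose supports have diameters tending to
zero. Replace $Y_\tau$ there by $\sum_i\chi_i(\tau)(Y^i+c_iW)$, where $Y^i$ is an
analytic section approximating $Y_\tau$ at a point of the support of $\chi_i$. If
the errors and the $c_i$ are small and tend to zero, this is again a continuous
extension. By theorem~\ref{thm:analytic}, for almost every $W$ it takes its values
in $\Jcal_{fin}$.
\end{proof}

\section{Conclusion and final remarks}\label{sec:conclusion}
If $C$ is finitely rigid, the stable maps with image in $C$ form an open and closed
subset of every moduli space $\overline{\Mod}_g(M,\beta;J)$ with $\beta\neq0$. So
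$C$ has a well-defined contribution to the Gromov-Witten invariants. This is the
consequence of rigidity which motivates \cite{BP} and \cite{E}. By
theorem~\ref{thm:main}, it holds for every member of a suitably perturbed family,
including the members for which $C$ is singular or its covers have infinitesimal
deformations.

Three questions are not settled here. First, if $c_1(M)\neq0$ and
$\dim P\geq2N_M$, curves of Chern number zero may converge to a union of curves of
positive and negative Chern numbers. Part (a) says nothing about such limits, and
we do not prove finiteness in this range. Second, the families of
theorem~\ref{thm:main} are dense, and they have full measure in the analytic models
\eqref{eq:family}, but we do not show that they are residual among smooth families.
Third, the proof gives no explicit bound on the exponent in
definition~\ref{defn:rigid} or on the number of curves.

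\begin{thebibliography}{vdDM}
\bibitem[BS]{BS} Bai, S., Swaminathan, M., Bifurcations of embedded curves and
towards an extension of Taubes' Gromov invariant to Calabi-Yau $3$-folds,
arXiv:2106.01206.
\bibitem[BM]{BM} Bierstone, E., Milman, P., Semianalytic and subanalytic sets,
\emph{Publ. Math. IH\'ES} 67 (1988), 5--42.
\bibitem[BP]{BP} Bryan, J., Pandharipande, R., BPS states of curves in Calabi-Yau
$3$-folds, \emph{Geom. Topol.} 5 (2001), 287--318.
\bibitem[CS]{CS} Choi, H. I., Schoen, R., The space of minimal embeddings of a
surface into a three-dimensional manifold of positive Ricci curvature,
\emph{Invent. Math.} 81 (1985), 387--394.
\bibitem[DW1]{DW1} Doan, A., Walpuski, T., Castelnuovo's bound and rigidity in
almost complex geometry, \emph{Adv. Math.} 379 (2021), arXiv:1809.04731.
\bibitem[DW2]{DW2} Doan, A., Walpuski, T., Equivariant Brill-Noether theory for
elliptic operators and super-rigidity of $J$-holomorphic maps, arXiv:2006.01352.
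\bibitem[Do]{Do} Douady, A., Le probl\`eme des modules pour les sous-espaces
analytiques compacts d'un espace analytique donn\'e, \emph{Ann. Inst. Fourier}
16 (1966), 1--95.
\bibitem[vdD]{vdD} van den Dries, L., \emph{Tame topology and o-minimal
structures}, Cambridge University Press, 1998.
\bibitem[vdDM]{vdDM} van den Dries, L., Miller, C., On the real exponential field
with restricted analytic functions, \emph{Israel J. Math.} 85 (1994), 19--56.
\bibitem[E]{E} Eftekhary, E., On finiteness and rigidity of $J$-holomorphic curves
in symplectic three-folds, \emph{Adv. Math.} 289 (2016), arXiv:0810.1640.
\bibitem[IP]{IP} Ionel, E. N., Parker, T., The Gopakumar-Vafa formula for
symplectic manifolds, \emph{Ann. of Math.} 187 (2018), 1--64.
\bibitem[IS]{IS} Ivashkovich, S., Shevchishin, V., Gromov compactness theorem for
stable curves, arXiv:math/9903047.
\bibitem[KH]{KH} Kaloshin, V., Hunt, B., Stretched exponential estimates on growth
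of the number of periodic points for prevalent diffeomorphisms I,
\emph{Ann. of Math.} 165 (2007), 89--170.
\bibitem[KL]{KL} Kutzschebauch, F., Loose, F., Real analytic structures on a
symplectic manifold, \emph{Proc. Amer. Math. Soc.} 128 (2000), 3009--3016.
\bibitem[MS]{MS} McDuff, D., Salamon, D., \emph{$J$-holomorphic curves and
symplectic topology}, second edition, AMS, Providence, RI, 2012.
\bibitem[Mo]{Mo} Morrey, C. B., On the analyticity of the solutions of analytic
non-linear elliptic systems of partial differential equations I,
\emph{Amer. J. Math.} 80 (1958), 198--218.
\bibitem[To]{To} Tougeron, J.-C., \emph{Id\'eaux de fonctions diff\'erentiables},
Springer, 1972.
\bibitem[W]{W} Wendl, C., Transversality and super-rigidity for multiply covered
holomorphic curves, \emph{Ann. of Math.} 198 (2023), 93--230.
\bibitem[Z]{Z} Zhang, Z., Area bounds for the genus and total curvature of simple
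pseudoholomorphic curves, \emph{preprint}, arXiv:2611.39204.
\end{thebibliography}
\end{document}
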